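\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\title{On Compact Quotients of Flag Domains\\ of Semi-simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ad}{\operatorname{Ad}}
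\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple Lie group and $D=G/L$ a measurable flag domain. If $L$ is compact, then $D$ has compact quotients by discrete subgroups of $G$. We determine the domains with non-compact isotropy which have such quotients, up to one family belonging to the groups $SO(p,q)$ with $p$ odd. Using slices which meet every $G$-translate of the base cycle in exactly one point, together with a signature argument of Novikov type, we show that a compact quotient can exist only if the normal bundle of the base cycle has trivial rational Pontryagin classes. The same obstruction holds for all semi-simple symmetric spaces. In particular, Kobayashi's conjecture on compact quotients is proved for the measurable flag domains of all Hermitian and all exceptional simple groups, and for the complex and quaternionic pseudo-hyperbolic spaces.
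\end{abstract}

\section{Introduction}

Let $G$ be a connected semi-simple Lie group with finite centre and $K$ a maximal compact subgroup. An open $G$-orbit $D$ in a flag manifold $Z=G^{\C}/Q$ is called a flag domain. It is \emph{measurable} if it carries an invariant volume form, which is always the case when $G$ has a compact Cartan subgroup. The measurable flag domains are the elliptic adjoint orbits: $D=G/L$, where $L$ is the centralizer of an element $\xi\in\fk$ (\cite{W}). Such a domain contains the compact complex manifold $C_0=K/(K\cap L)$, its \emph{base cycle}.

\medskip\noindent
The translates of $C_0$ entered the subject as a tool for studying the quotients $\Gamma\backslash D$ (\cite{GS}, \cite{WeW}). The space which they form is now known (see \cite{HW} and \cite{FH} for open orbits and \cite{N} for all orbits). Here we use the cycles to decide which domains have compact quotients at all.

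\medskip\noindent
A homogeneous space $G/H$ is said to \emph{have a compact quotient} if a discrete subgroup of $G$ acts on it properly and cocompactly. If $H$ is compact, such subgroups exist by a theorem of Borel (\cite{Bo2}). For non-compact reductive $H$, Kobayashi has conjectured that they exist only if a connected reductive subgroup of $G$ acts properly and cocompactly (see \cite{KY}). Among the flag domains of simple groups this construction is known to work for
$$
SU(2,2n)/U(1,2n),\qquad SO(2,2n)/U(1,n),\qquad SO(3,4)/(SO(2)\times SO(1,4)),
$$
with the subgroups $Sp(1,n)$, $SO(1,2n)$ and $G_{2(2)}$ respectively (\cite{Ku}, \cite{K1}, \cite{KY}).

\medskip\noindent
Many obstructions have been found (see for example \cite{CM}, \cite{K2}, \cite{BL}, \cite{Be}, \cite{Mo}, \cite{Th} and \cite{KT}). The one closest to ours is due to Kassel, Morita and Tholozan (\cite{KMT}). They show that if $G/H$ has a compact quotient, then the sphere bundle of the normal bundle $N$ of $K/(K\cap H)$ is fibre homotopy trivial. Since $J$-groups are finite, this leads to divisibility conditions. For instance, the domain of positive lines in $\C^{p,q}$ has $C_0=\mathbb P_{p-1}$ and $N=\mathcal O(1)^{\oplus q}$, and for each $p$ the condition is satisfied by infinitely many $q$.

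\medskip\noindent
Let $\varphi(m)$ be the number of integers $0<j\le m$ which are congruent to $0,1,2$ or $4$ modulo $8$. Our main result is the following.

\begin{thm}\label{main}
Let $G$ be simple and let $D=G/L$ be a measurable flag domain of positive dimension with $L$ non-compact. If $D$ has a compact quotient, then $(\fg,\fl)$ is isomorphic to one of the pairs
\begin{enumerate}
\item $(\su(2,2n),\mathfrak u(1,2n))$ with $n\ge1$;
\item $(\so(2,2n),\mathfrak u(1,n))$ with $n\ge2$;
\item $(\so(p,q),\so(1,q)\oplus\fl_c)$ with $\fl_c$ compact, $p\ge3$ odd and $q$ divisible by $2^{\varphi(p-1)}$.
\end{enumerate}
\end{thm}

Compact quotients do exist in the first two cases and for $(p,q)=(3,4)$. We do not decide the other members of the third family. Apart from these, Kobayashi's conjecture therefore holds for all measurable flag domains of simple groups. The theorem rests on a general obstruction.

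\begin{thm}\label{obstruction}
Let $G$ be linear and let $H$ be either a symmetric subgroup or the centralizer of a compact torus, stable under the Cartan involution. If $G/H$ has a compact quotient, then the normal bundle of $K/(K\cap H)$ in $G/H$ has trivial rational Pontryagin classes.
\end{thm}

For the indefinite analogues of the complex and quaternionic hyperbolic spaces we obtain a complete answer.

\begin{cor}\label{space forms}
Let $p\ge2$ and $q\ge1$. The space $U(p,q)/(U(1)\times U(p-1,q))$ has a compact quotient if and only if $p=2$ and $q$ is even. The space $Sp(p,q)/(Sp(1)\times Sp(p-1,q))$ has none.
\end{cor}

\noindent
Tholozan has conjectured that every compact quotient is virtually fibred by translates of $C_0$ (\cite{Th}), which would force $N$ to be trivial. Theorem \ref{obstruction} proves a consequence of this without producing a fibration. For the tangential analogues of symmetric spaces, where the acting group is a motion group, Pontryagin classes were used as obstructions by Tojo (\cite{To}), following \cite{KY}.

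\medskip\noindent
The proof starts from a property of the Schubert slices of \cite{HW} and \cite{N}: such a slice meets each $G$-translate of $C_0$ in exactly one point. Schubert slices are not invariant under $K\cap H$, so they do not form a family over the base cycle. In Section 3 we use a decomposition of Mostow to construct invariant slices with the same property. If $\Gamma$ acts properly and cocompactly, each slice is then a model of $\Gamma$ up to bounded error. In Section 4 this yields bounded homotopy equivalences between the fibres of $N$.

\medskip\noindent
Signatures are invariant under bounded equivalences over Euclidean space. This is the principle behind the topological invariance of rational Pontryagin classes (\cite{No}, \cite{PRW}), and it has been applied to aspherical manifolds in \cite{FW}. In Section 5 we prove the version which we need by Gromov's method of flat bundles (\cite{Gr}). Theorem \ref{obstruction} follows in Section 6, in a stronger form which also constrains the cohomology of $\Gamma$.

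\medskip\noindent
For a flag domain, the first Pontryagin class is a quadratic form on a Cartan subalgebra of $\fk$, and the obstruction makes this form invariant under the Weyl group of $K$. The non-Hermitian groups are treated in Section 7 and the Hermitian groups in Section 8.

\section{Preliminaries and Notations}

\subsection{Notations}

From now on $G$ is linear. This is no restriction in Theorem \ref{main}, since $L$ contains the centre and $G$ can be replaced by its adjoint group. Let $\theta$ be the Cartan involution and $\fg=\fk\oplus\fp$ the Cartan decomposition. The symmetric space $X=G/K$, with base point $o$, carries the metric defined by the Killing form.

\medskip\noindent
Let $H=K_H\exp\fp_H$ be a closed $\theta$-stable subgroup with finitely many components, where $K_H=K\cap H$ and $\fp_H=\fp\cap\mathfrak h$. Let $\fn$ be the orthogonal complement of $\fp_H$ in $\fp$ and put
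$$
D=G/H,\qquad C_0=K/K_H,\qquad X_H=H.o,\qquad d=\dim\fn .
$$
The normal bundle of $C_0$ in $D$ is $N=K\times_{K_H}\fn$. We assume that $d>0$, since otherwise $N=0$.

\medskip\noindent
A point $x=gK$ of $X$ defines the \emph{cycle} $C_x=gC_0$ in $D$, and a point $y=gH$ of $D$ defines the totally geodesic \emph{leaf} $X_y=gX_H$ in $X$. They are related by
$$
y\in C_x\iff x\in X_y .
$$
Recall that a subspace $\mathfrak e\subset\fp$ is a Lie triple system if $[[\mathfrak e,\mathfrak e],\mathfrak e]\subset\mathfrak e$. In that case $\exp(\mathfrak e).o$ is a complete totally geodesic submanifold.

\begin{defn}
The subgroup $H$ is \emph{admissible} if there are $K_H$-stable Lie triple systems
$$
\fp=\fp_0\supset\fp_1\supset\dots\supset\fp_r=\fp_H
$$
such that the orthogonal complement $\fn_j$ of $\fp_j$ in $\fp_{j-1}$ is also a Lie triple system for every $j$.
\end{defn}

\begin{lem}\label{admissible}
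The subgroups in Theorem \ref{obstruction} are admissible.
\end{lem}

\begin{proof}
For a symmetric subgroup take $r=1$. The spaces $\fp_H$ and $\fn$ are the eigenspaces in $\fp$ of an involution of $\fg$.

Now let $H$ be the centralizer of a torus $S\subset K$. Put $\fg_0=\fg$, and suppose that a subalgebra $\fg_{j-1}\supset\mathfrak h$ which is stable under $\theta$ and $H$ has been defined. If $\fg_{j-1}\ne\mathfrak h$, the image of $S$ in $GL(\fg_{j-1})$ is a non-trivial torus. It therefore contains an involution, whose fixed algebra we call $\fg_j$. The process ends at $\mathfrak h$, and $\fp_j=\fp\cap\fg_j$ has the required properties.
\end{proof}

\subsection{Compact quotients}

We will use the following criterion.

\begin{thm}[\cite{K2}]\label{Kobayashi}
Let $H'$ be a second subgroup of the above type. If $\fp_{H'}\subset\Ad(K)\fp_H$ and $\dim\fp_{H'}>\dim\fp_H$, then $G/H$ has no compact quotient.
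\end{thm}

The case $H'=G$ excludes all $H$ whose real rank equals that of $G$.

\medskip\noindent
For the rest of the paper, $\Gamma$ is a discrete subgroup of $G$ which acts properly and cocompactly on $D$. It is finitely generated, so by Selberg's lemma we may assume that it is torsion-free. It then acts freely on $D$ and on $X$. We put
$$
M=\Gamma\backslash D,\qquad \cM=\Gamma\backslash G/K_H,\qquad \cX=\Gamma\backslash X .
$$
The manifold $\cM$ is a bundle over $\cX$ with fibre $C_0$. It is also a bundle over the compact manifold $M$ with contractible fibre $X_H$, and hence is homotopy equivalent to $M$. For $R\ge0$ let $B_R$ be the set of points of $X$ at distance at most $R$ from $\Gamma.o$.

\begin{lem}\label{bounded}
\begin{enumerate}
\item For every $R$ there is $\delta(R)$ such that $X_y\cap B_R$ has diameter at most $\delta(R)$ for all $y\in D$.
\item There are $R_0$ and a continuous $\Gamma$-equivariant map $b:D\to B_{R_0}$ such that $b(y)\in X_y$ for all $y\in D$.
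\end{enumerate}
\end{lem}

\begin{proof}
For the first statement we may restrict $y$ to a compact set whose $\Gamma$-translates cover $D$. Suppose that $x\in X_y$ and $\dist(x,\gamma o)\le R$. Then $\gamma^{-1}y$ lies in the union of the cycles $C_{x'}$ with $\dist(x',o)\le R$. This union is compact, so only finitely many $\gamma$ occur. Thus all the sets $X_y\cap B_R$ in question lie in one ball.

For the second statement choose a section of $\cM\to M$, lift it to $D\to G/K_H$ and project to $X$. The image lies in some $B_{R_0}$ because $M$ is compact.
\end{proof}

\section{Slices transversal to all cycles}

In Sections 3 to 6 the subgroup $H$ is admissible. For $A=A_1+\dots+A_r\in\fn$ with $A_j\in\fn_j$, put
$$
\sigma(A)=\exp A_1\cdots\exp A_r .
$$
Then $\sigma(\Ad(k)A)=k\sigma(A)k^{-1}$ for $k\in K_H$.

\begin{prop}\label{slice}
The map $\fn\times X_H\to X$, $(A,x)\mapsto\sigma(A)x$, is a diffeomorphism. In particular, the slice $\sigma(\fn)H/H$ meets every cycle $C_x$ in exactly one point.
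\end{prop}

\begin{proof}
We apply Mostow's decomposition (\cite{Ms}) $r$ times. The submanifold $X_{j-1}=\exp(\fp_{j-1}).o$ is a Hadamard manifold, and $\exp(\fn_j).o$ is complete and totally geodesic in it. For $A_j\in\fn_j$ the transvection $\exp A_j$ preserves both. It carries the normal space $\fp_j$ at $o$ to the normal space at $\exp(A_j)o$. Since the normal exponential map is a diffeomorphism, so is
$$
\fn_j\times X_j\to X_{j-1},\qquad (A_j,x)\mapsto\exp(A_j)x .
$$
Composing these maps gives the first statement. The second follows because $\sigma(A)H\in C_x$ is equivalent to $x\in\sigma(A)X_H$.
\end{proof}

\noindent
Define $\lambda:X\to\fn$ by $x\in\sigma(\lambda(x))X_H$. This map is $K_H$-equivariant and its fibres are leaves. We do not claim that it is Lipschitz, and to measure distances we use a second map. Let $\log:X\to\fp$ be the inverse of $A\mapsto\exp(A)o$ and put
$$
c=\pr_{\fn}\circ\log:X\to\fn .
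$$
The map $c$ is $K_H$-equivariant and $c^{-1}(0)=X_H=\lambda^{-1}(0)$. It is $1$-Lipschitz, since $X$ has non-positive curvature.

\begin{lem}\label{proper}
Let $\Omega\subset G$ be compact and let $R,C\ge0$. The set of $x\in B_R$ such that $|c(g^{-1}x)|\le C$ for some $g\in\Omega$ is bounded.
\end{lem}

\begin{proof}
For such $x$ and $g$, let $A=\log(g^{-1}x)$ and let $A'$ be its $\fp_H$-component. Choose $k\in K$ which minimizes $|A-\Ad(k)A'|$. The minimum is at most $C$, and differentiation with respect to $k$ gives $[A,\Ad(k)A']=0$. Thus $A$ and $\Ad(k)A'$ are tangent to a common flat, and
$$
\dist\big(x,\,gk\exp(A')o\big)=|A-\Ad(k)A'|\le C .
$$
Take $R'\ge R+C$ with $\Omega.o\subset B_{R'}$. The points $go$ and $gk\exp(A')o$ both belong to $B_{R'}$ and to the leaf $gkX_H$. By Lemma \ref{bounded}, $\dist(x,go)\le C+\delta(R')$.
\end{proof}

\section{Comparison of two slices}

For $u=gK_H\in G/K_H$, let $V_u$ be the fibre at $u$ of the Euclidean vector bundle $G\times_{K_H}\fn$. It parametrizes the slice $g\sigma(\fn)H/H$. Our aim is to compare any two of these fibres.

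\begin{prop}\label{comparison}
For $u,v\in G/K_H$ there are maps
$$
f:V_u\to V_v,\qquad f':V_v\to V_u,\qquad \tau:V_v\to V_v
$$
and a homotopy $h_t$ from $\id_{V_u}$ to $f'f$ with the following properties.
\begin{enumerate}
\item They depend continuously and $\Gamma$-equivariantly on $(u,v)$.
\item The maps $f$ and $\tau$ are proper, locally uniformly in $(u,v)$, and have degree $\pm1$.
\item There is a constant $R$, independent of $(u,v)$, such that
$$
|\tau ff'-\tau|\le R\qquad\text{and}\qquad|\tau fh_t-\tau f|\le R .
$$
\end{enumerate}
\end{prop}

\begin{proof}
For $u=gK_H$ define $\beta_u:V_u\to B_{R_0}$ and $\lambda_u,c_u:X\to V_u$ by
$$
\beta_u[g,A]=b(g\sigma(A)H),\qquad \lambda_u(x)=[g,\lambda(g^{-1}x)],\qquad c_u(x)=[g,c(g^{-1}x)] .
$$
These maps do not depend on the choice of $g$ and are $\Gamma$-equivariant. Since $b(y)\in X_y$, we have
\begin{equation}\label{left inverse}
\lambda_u\beta_u=\id .
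\end{equation}
The points $x$ and $\beta_u\lambda_u(x)$ lie on the same leaf. Hence, for $R_1\ge R_0$,
\begin{equation}\label{right inverse}
\dist(x,\beta_u\lambda_u(x))\le\delta(R_1)\qquad(x\in B_{R_1}).
\end{equation}

Put $f=\lambda_v\beta_u$, $f'=\lambda_u\beta_v$ and $\tau=c_v\beta_v$. For $w\in V_u$ let $x_t(w)$, $0\le t\le1$, be the geodesic from $\beta_u(w)$ to $\beta_vf(w)$, and put $h_t(w)=\lambda_u(x_t(w))$. By (\ref{left inverse}), $h_0=\id$, and by definition $h_1=f'f$. The first property is clear.

By (\ref{right inverse}), the geodesic $x_t(w)$ has length at most $\delta(R_0)$, so it stays in $B_{R_0+\delta(R_0)}$. Using (\ref{right inverse}) again, we see that in each of the pairs
\begin{equation}\label{pairs}
(\beta_vf,\ \beta_u),\qquad(\beta_uf',\ \beta_v),\qquad(\beta_uh_t,\ \beta_u)
\end{equation}
the two maps are at uniformly bounded distance. The same then holds for $(\beta_vff',\beta_v)$ and $(\beta_vfh_t,\beta_vf)$. Since $c_v$ is $1$-Lipschitz, the third property follows.

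By (\ref{left inverse}) the maps $\beta_u$ are proper, locally uniformly in $u$. By (\ref{pairs}) the same is true of $f$, $f'$ and the homotopy $h$. Thus $\deg f'\cdot\deg f=1$. The properness of $\tau$ follows from Lemma \ref{proper}.

It remains to compute $\deg\tau$. Let $v=gK_H$. In suitable global coordinates on $X$, each of $\lambda_v$ and $c_v$ is a linear projection with zero set $gX_H$. Both therefore induce isomorphisms
$$
H_d(X,X\setminus gX_H)\to H_d(V_v,V_v\setminus\{0\})\cong\mathbb Z .
$$
By (\ref{left inverse}), $\beta_v$ induces the inverse of the first one. So $\tau^{-1}(0)=\{0\}$, and the local degree of $\tau$ at $0$ is $\pm1$. As $\tau$ is proper, this is its degree.
\end{proof}

\noindent
Let $u$ run over $C_0$ and keep $v$ fixed. This gives a proper map $N\to V_v$ of degree $\pm1$ on each fibre. We thereby recover, for admissible $H$, the stable form of the theorem of \cite{KMT}.

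\begin{cor}\label{J}
The sphere bundle of $N$ is stably fibre homotopy trivial. In particular, the Stiefel-Whitney classes of $N$ vanish.
\end{cor}

\section{The signature of bounded equivalences}

Let $\cL=1+\cL_1+\cL_2+\cdots$ be the Hirzebruch class. Let $e\ge3$ be odd and let $\epsilon$ be a generator of $H^e_c(\R^e;\mathbb Z)$. The following statement is known in bounded surgery theory (compare \cite{PRW}). We include a proof along the lines of \cite{Gr}.

\begin{prop}\label{signature}
Let $E_1$ and $E_2$ be oriented smooth manifolds of dimension $4k+e$. Let $f:E_1\to E_2$ be a proper map of degree one, let $\tau_2:E_2\to\R^e$ be proper, and put $\tau_1=\tau_2f$. Suppose that there are a map $f':E_2\to E_1$, a homotopy $h_t$ from $\id$ to $f'f$ and a constant $R$ with
$$
|\tau_1f'-\tau_2|\le R\qquad\text{and}\qquad|\tau_1h_t-\tau_1|\le R .
$$
Then
$$
\langle\cL_k(E_1)\cup\tau_1^*\epsilon,[E_1]\rangle=\langle\cL_k(E_2)\cup\tau_2^*\epsilon,[E_2]\rangle .
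$$
\end{prop}

We begin with some preparations. After a sufficiently fine approximation and an increase of $R$, we may assume that $f$ and $\tau_2$ are smooth.

\medskip\noindent
Let $P$ be the product of $(e-1)/2$ closed oriented surfaces of genus two. It embeds in $\R^e$ as a hypersurface. Indeed, a tubular neighbourhood of a closed hypersurface $P'\subset\R^a$ gives an open subset $P'\times\R^3$ of $\R^{a+2}$, and the next surface can be placed in $\R^3$.

\medskip\noindent
After a dilation, $P$ has a tubular neighbourhood $U=P\times(-1,1)$ which contains all balls of radius $2R$ centred on $P$. Replacing $P$ by a nearby parallel copy, we may assume that $\tau_1$ and $\tau_2$ are transversal to $P$, and that $U$ still contains the closed balls of radius $R$ centred on $P$. Put
$$
Y_j=\tau_j^{-1}(P),\qquad U_j=\tau_j^{-1}(U).
$$
The closed oriented manifold $Y_j$ has dimension $2m=4k+e-1$. It divides $U_j$ into two manifolds $U_j^\pm$ with boundary $Y_j$, corresponding to the two sides of $P$.

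\medskip\noindent
A Fuchsian representation in $SU(1,1)$ defines a flat Hermitian bundle on a surface of genus two. Its positive and negative parts are line bundles of opposite non-zero degrees. Let $\cH$ be the external tensor product of these bundles on $P$, extended to $U$. Then $\operatorname{ch}(\cH^+-\cH^-)$ is a non-zero multiple of the top class of $P$.

\medskip\noindent
In the rest of this section, homology and cohomology have coefficients in $\tau_j^*\cH$. The intersection form on $H_m(Y_j)$, multiplied by $i$ if $m$ is odd, is a non-degenerate Hermitian form. Let $s_j$ be its signature. By the twisted signature theorem (\cite{At}, \cite{Lu}),
$$
s_j=\pm2^m\big\langle\tau_j^*\operatorname{ch}(\cH^+-\cH^-)\cup\textstyle\sum_a4^{-a}\cL_a(Y_j),[Y_j]\big\rangle ,
$$
with a sign which depends only on $m$. The normal bundle of $Y_j$ is trivial, so this becomes
\begin{equation}\label{twisted}
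s_j=C\,\langle\cL_k(E_j)\cup\tau_j^*\epsilon,[E_j]\rangle ,
\end{equation}
where $C\ne0$ is independent of $j$. We have to show that $s_1=s_2$.

\medskip\noindent
Let $I_j^\pm$ be the kernel of $H_m(Y_j)\to H_m(U_j^\pm)$. Under Poincar\'e duality it corresponds to the image of $H^m_c(U_j^\pm)\to H^m(Y_j)$. It is therefore isotropic, by Stokes' theorem. Let $J$ be the kernel of $f_*:H_m(Y_1)\to H_m(Y_2)$.

\begin{lem}\label{dies}
$J\subset I_1^++I_1^-$.
\end{lem}

\begin{proof}
By the two bounds, $f'$ maps $Y_2$ into $U_1$ and $h_t$ maps $Y_1$ into $U_1$. Hence the inclusion $Y_1\to U_1$ is homotopic to the composition $Y_1\to Y_2\to U_1$ of $f$ and $f'$.

On $Y_2$ we identify $(\tau_1f')^*\cH$ with $\tau_2^*\cH$ by parallel transport along straight segments. This is compatible with transport along the homotopy. Indeed, for $y\in Y_1$ both paths from $\tau_1(y)$ to $\tau_1f'f(y)$ stay in the ball of radius $R$ about $\tau_1(y)$, which is simply connected and contained in $U$.

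Consequently every class in $J$ vanishes in $H_m(U_1)$. By the Mayer-Vietoris sequence, the kernel of $H_m(Y_1)\to H_m(U_1)$ is $I_1^++I_1^-$.
\end{proof}

\noindent
{\it Proof of Proposition \ref{signature}}. Let $f^!:H_m(Y_2)\to H_m(Y_1)$ be the map which corresponds to $f^*$ under Poincar\'e duality. Since $f:Y_1\to Y_2$ has degree one, $f^!$ is an isometric embedding and $f_*f^!=\id$. Moreover,
$$
H_m(Y_1)=f^!H_m(Y_2)\oplus J
$$
is an orthogonal decomposition, and $\id-f^!f_*$ is the projection onto $J$.

Clearly $f_*I_1^\pm\subset I_2^\pm$. The maps $f:U_1^\pm\to U_2^\pm$ are proper, so also $f^!I_2^\pm\subset I_1^\pm$. The projection onto $J$ therefore preserves $I_1^\pm$, and Lemma \ref{dies} gives
$$
J=(J\cap I_1^+)+(J\cap I_1^-).
$$
A non-degenerate Hermitian space which is the sum of two isotropic subspaces has signature zero. Thus $s_1=s_2$, and the result follows from (\ref{twisted}).\hfill$\square$

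\section{Pontryagin classes of the normal bundle}

Let $\cN=\Gamma\backslash(G\times_{K_H}\fn)$. This is a vector bundle on $\cM$, and it restricts to $N$ on the fibre $C_0$ of $\cM\to\cX$. Let $\pr_1$ and $\pr_2$ be the projections of $\cM\times_{\cX}\cM$ to $\cM$.

\begin{thm}\label{Pontryagin}
The bundles $\pr_1^*\cN$ and $\pr_2^*\cN$ have the same rational Pontryagin classes.
\end{thm}

\begin{proof}
We show by induction on $k\ge1$ that they have the same class $\cL_k$. By Thom's theorem, rational homology is spanned by images of closed oriented manifolds. So let $S$ be a closed connected oriented manifold of dimension $4k$ which maps to $\cM\times_{\cX}\cM$, and let $V_1$ and $V_2$ be the pull-backs of the two bundles to $S$.

The maps of Proposition \ref{comparison} are $\Gamma$-equivariant. They therefore define fibre preserving maps $f:V_1\to V_2$, $f':V_2\to V_1$, $\tau:V_2\to V_2$ and a homotopy $h_t$. Passing to a double cover of $S$ if necessary, we orient $V_2$. We then orient $V_1$ so that $f$ has degree one on the fibres.

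Choose a Euclidean bundle $V'$ with $V_2\oplus V'\cong S\times\R^e$, where $e\ge3$ is odd. Let $E_j$ be the total space of $V_j\oplus V'$, and extend all the maps by the identity of $V'$. Let $\tau_2$ be the composition of the extension of $\tau$ with the projection $S\times\R^e\to\R^e$. Since $S$ is compact, $f$ and $\tau_2$ are proper, and the hypotheses of Proposition \ref{signature} hold.

On the fibres, $\tau_1$ and $\tau_2$ have the same degree $\pm1$. Up to a common sign, $\tau_j^*\epsilon$ is therefore the Thom class of $E_j\to S$. We obtain
$$
\langle\cL(S)\cL(V')\cL(V_1),[S]\rangle=\langle\cL(S)\cL(V')\cL(V_2),[S]\rangle .
$$
By the induction hypothesis, the difference of the two sides is $\langle\cL_k(V_1)-\cL_k(V_2),[S]\rangle$. This completes the induction. The Hirzebruch class determines the rational Pontryagin classes.
\end{proof}

\noindent
Restricting to $C_0\times\{\text{point}\}$ and using Lemma \ref{admissible}, we obtain Theorem \ref{obstruction}. As an example, consider $SO(p'+p'',q)/(SO(p')\times SO(p'',q))$ with $p',p''\ge2$ and $q\ge1$. Here $C_0$ is a Grassmannian and $N$ is the sum of $q$ copies of the tautological bundle. Its first rational Pontryagin class is not zero, so there is no compact quotient.

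\medskip\noindent
From now on $G$ is simple and $H=L$ is the centralizer of a non-zero element $\xi\in\fk$. The group $L$ is connected, and we assume that $\fp_L\ne0$. Let $T$ be a maximal torus of $K$ with $\xi\in\ft$, and let $W$ be the Weyl group of $K$. We regard weights as real linear forms on $\ft$.

\medskip\noindent
Consider the bundle $\pi:\cF=\Gamma\backslash G/T\to\cX$ and the characteristic homomorphism
$$
\chi:\R[\ft]\to H^*(\cF;\R).
$$
It maps $\R[\ft]^W$ into $\pi^*H^*(\cX;\R)$. By Borel's theorem (\cite{Bo1}), its restriction to the fibre identifies $H^*(K/T;\R)$ with $\R[\ft]/I$, where $I$ is the ideal generated by the homogeneous invariants of positive degree. By the Leray-Hirsch theorem, $H^*(\cF;\R)$ is a free $H^*(\cX;\R)$-module, and any homogeneous lift of a basis of $\R[\ft]/I$ gives a basis.

\medskip\noindent
Define a quadratic form on $\ft$ by
$$
\Phi=\frac12\sum\beta^2 ,
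$$
where $\beta$ runs over the weights of $T$ on $\fp_L^{\C}$, with multiplicities.

\begin{cor}\label{Phi}
The class $\chi(\Phi)$ belongs to $\pi^*H^4(\cX;\R)$. In particular, $\Phi\in I$.
\end{cor}

\begin{proof}
The class $\chi(\Phi)$ is the first Pontryagin class of the bundle on $\cF$ associated to $\fp_L$. The sum of this bundle and the pull-back of $\cN$ is $\pi^*T\cX$. By Theorem \ref{Pontryagin}, the two pull-backs of $\chi(\Phi)$ to $\cF\times_{\cX}\cF$ therefore agree.

Let $a_0=1,a_1,a_2,\dots$ be a Leray-Hirsch basis of $H^*(\cF;\R)$. Then the products $\pr_1^*a_i\cup\pr_2^*a_j$ form a basis for the fibre product. Hence only $a_0$ occurs in the expansion of $\chi(\Phi)$.
\end{proof}

\noindent
We will also need the invariant $2$-forms on $D$. For $\eta$ in the centre of $\fl$, let $\omega_\eta$ be the closed invariant form whose pull-back to $G$ is $d\langle\eta,\vartheta\rangle$. Here $\vartheta$ is the Maurer-Cartan form and $\langle\ ,\ \rangle$ is the Killing form. The form $\omega_\xi$ is symplectic. With $m=\dim_{\C}D$ we thus have
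\begin{equation}\label{volume}
\int_M\omega_\xi^m\ne0 .
\end{equation}

\section{Flag domains of non-Hermitian groups}

In this section $\fk$ is semi-simple. Our goal is the following.

\begin{thm}\label{non-Hermitian}
If $G$ is not of Hermitian type, then $(\fg,\fl)$ belongs to the third family in Theorem \ref{main}.
\end{thm}

We first recall a special case of a theorem of Benoist and Labourie, with its proof.

\begin{lem}[\cite{BL}]\label{centre}
No non-zero element of $\fp_L$ is central in $\fl$.
\end{lem}

\begin{proof}
If $\eta\in\fp_L$ is central, then $\langle\eta,\vartheta\rangle$ descends to $\cM$. Since $\cM\to M$ is a homotopy equivalence, $\omega_\eta$ is exact on $M$. Hence $\int_M\omega_{\xi+t\eta}^m$ does not depend on $t$.

The square of this integral is a non-zero constant times the determinant of $\ad(\xi+t\eta)$ on $\fg/\fl$. The operators $\ad\xi$ and $\ad\eta$ commute and are semi-simple, and $\ad\xi$ is invertible on $\fg/\fl$. So the determinant is constant only if $\ad\eta$ vanishes on $\fg/\fl$. In that case $\eta=0$.
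\end{proof}

\noindent
There are no linear $W$-invariants, so Corollary \ref{Phi} says that $\Phi$ is $W$-invariant. Its kernel
$$
\ft'=\{A\in\ft:[A,\fp_L]=0\}
$$
is therefore of the form $\ft\cap\fk'$ for an ideal $\fk'$ of $\fk$. It contains $\xi$, and $\fp_L$ is the centralizer of $\xi$ in $\fp$. Consequently,
\begin{equation}\label{zero weight}
\fp_L=\{A\in\fp:[\ft',A]=0\}.
\end{equation}

\subsection{Case {\rm I}: $\fk'$ is all of $\fk$}

By (\ref{zero weight}), $\ft\oplus\fp_L$ is the centralizer of $\ft$ in $\fg$. This is a Cartan subalgebra, so $\fp_L$ is abelian. The connected group $K_L$ acts trivially on $\fp_L$, because its maximal torus does. Thus $\fp_L$ is central in $\fl$, contrary to Lemma \ref{centre}.

\subsection{Case {\rm II}: $\fk'$ is a proper ideal}

Here $\fk$ is not simple. By Cartan's classification, $\fg$ is $\so(p,q)$ with $p,q\ge3$, or $\mathfrak{sp}(p,q)$, or one of the five quaternionic exceptional algebras. By (\ref{zero weight}), every simple ideal of $\fk'$ has a zero weight on $\fp^{\C}$.

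\medskip\noindent
For $\mathfrak{sp}(p,q)$ and the exceptional algebras, $\fk$ has two simple ideals, and $\fp^{\C}$ is the tensor product of an irreducible symplectic representation of each. Such a representation has no zero weight. Thus $\fg=\so(p,q)$ and $\fp=\R^p\otimes\R^q$.

\medskip\noindent
For even $p$, no simple ideal of $\so(p)$ has a zero weight on $\C^p$. Interchanging $p$ and $q$ if necessary, we conclude that $\fk'=\so(p)$ with $p$ odd. By (\ref{zero weight}), $\fp_L=\ell\otimes\R^q$ for a line $\ell\subset\R^p$. Hence $\fl=\so(1,q)\oplus\fl_c$ with $\fl_c\subset\so(p-1)$.

\medskip\noindent
It remains to prove the divisibility, which is an instance of the obstruction of \cite{KMT}. Take $G=SO_0(p,q)$, and let $H$ be the stabilizer of the decomposition $\ell^\perp\oplus(\ell\oplus\R^q)$, where $\ell^\perp\subset\R^p$. This is a symmetric subgroup, and $H/L$ is compact. So $\Gamma$ acts properly and cocompactly on $G/H$.

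\medskip\noindent
The base cycle of $G/H$ is $\R\mathbb P^{p-1}$. The sum of its normal bundle and $q$ copies of the tautological line bundle is trivial. By Adams' theorem (\cite{Ad}), the class of that line bundle has order $2^{\varphi(p-1)}$ in the reduced $J$-group of $\R\mathbb P^{p-1}$. Corollary \ref{J} now shows that $2^{\varphi(p-1)}$ divides $q$. This proves Theorem \ref{non-Hermitian}.

\section{Flag domains of Hermitian groups}

Now $\fk$ has a one-dimensional centre $\mathfrak z$, and $\ft=\ft_0\oplus\mathfrak z$ with $\ft_0=\ft\cap[\fk,\fk]$. By Theorem \ref{Kobayashi}, the real rank of $L$ is smaller than that of $G$. In particular, $G$ has real rank at least two.

\medskip\noindent
Let $\Delta$ be the set of roots of $\fp^+$ and let $\Delta_L=\{\beta\in\Delta:\beta(\xi)=0\}$. Denote their cardinalities by $n$ and $l$, so that $0<l<n$. Write $\beta=\bar\beta+\zeta$, where $\bar\beta$ vanishes on $\mathfrak z$ and $\zeta$ vanishes on $\ft_0$. The form $\zeta$ is the same for all $\beta\in\Delta$, and $\sum_\Delta\bar\beta=0$. We have
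$$
\Phi=\Phi_0+2\zeta\nu+l\zeta^2,\qquad\text{where}\quad \Phi_0=\sum_{\Delta_L}\bar\beta^2\quad\text{and}\quad\nu=\sum_{\Delta_L}\bar\beta .
$$
Put $s=\zeta(\xi)$. Thus $\beta\in\Delta_L$ if and only if $\bar\beta(\xi)=-s$.

\begin{prop}\label{Hermitian}
The form $\Phi_0$ is $W$-invariant. If $s\ne0$, then $2l\ge n$.
\end{prop}

\begin{proof}
The degree one part of $I$ is $\R\zeta$. Its degree two part is spanned by $\zeta\ft^*$ and the invariant quadratic forms on $\ft_0$. The first statement therefore follows from Corollary \ref{Phi}. The same corollary then shows that $\chi(\zeta)\chi(\nu)\in\pi^*H^4(\cX;\R)$.

Now $\chi(\zeta)=\pi^*\kappa$, where $\kappa$ is a non-zero multiple of the class of the invariant K\"ahler form of $\cX$. Suppose that $s\ne0$. Then $\nu(\xi)=-ls\ne0$, so $\nu\notin I$. Thus $1$ and $\chi(\nu)$ are part of a Leray-Hirsch basis, and it follows that $\kappa=0$.

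Let $P$ be a homogeneous $W$-invariant polynomial of degree $j$ with $2j>n$. By Chern-Weil theory, $\chi(P)$ is the pull-back of the class of an invariant $2j$-form on $X$. Since $\dim_{\C}X=n$, the Lefschetz theorem for the exterior algebra shows that this form is the product of the K\"ahler form and another invariant form. Invariant forms on $X$ are closed, and $\kappa=0$. Hence $\chi(P)=0$.

On the other hand, let $\xi^*=\langle\xi,\cdot\rangle\in\ft^*$. The class $\chi(\xi^*)$ is a non-zero multiple of the pull-back of $[\omega_\xi]$. The map $H^*(M;\R)\to H^*(\cF;\R)$ is injective, by the Leray-Hirsch theorem for $\cF\to\cM$. So (\ref{volume}) gives $\chi(\xi^*)^m\ne0$.

The polynomial $(\xi^*)^m$ is invariant under the Weyl group of $K_L$. By Borel's theorem, the invariants of this group are generated over $\R[\ft]^W$ by homogeneous elements of degree at most $\dim_{\C}C_0$. Consequently $\chi(P)\ne0$ for some homogeneous $W$-invariant $P$ of degree
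$$
j\ge m-\dim_{\C}C_0=n-l .
$$
Therefore $2(n-l)\le n$.
\end{proof}

\subsection{Case {\rm I}: all roots have the same length}

\begin{lem}\label{two values}
We have $s\ne0$. As $\beta$ runs over $\Delta$, the number $\bar\beta(\xi)$ takes each of the values $s$ and $-s$ exactly $n/2$ times.
\end{lem}

\begin{proof}
In this case $W$ acts transitively on $\Delta$. Averaging $\Phi_0$ over $W$ gives $\Phi_0=\frac ln\sum_\Delta\bar\beta^2$. Put $t_\beta=\bar\beta(\xi)$. Evaluation at $\xi$ yields $\sum_\Delta t_\beta^2=ns^2$. Since $\Delta_L\ne\Delta$, this forces $s\ne0$, and so $2l\ge n$.

Summing over the $n-l$ elements of $\Delta\setminus\Delta_L$, we find
$$
\sum t_\beta=ls\qquad\text{and}\qquad\sum t_\beta^2=(n-l)s^2 .
$$
The Cauchy-Schwarz inequality gives $l\le n-l$. Hence equality holds, and $t_\beta=s$ on $\Delta\setminus\Delta_L$.
\end{proof}

\noindent
We apply this to the algebras which occur.

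\medskip\noindent
{\it The algebra $\su(p,q)$, $p,q\ge2$.} Here $\bar\beta=x_i-y_j$ with $\sum x_i=\sum y_j=0$. If neither the $x_i(\xi)$ nor the $y_j(\xi)$ all vanish, the differences take at least three values. We may therefore assume that all $y_j(\xi)$ are zero, and that $x_i(\xi)=-s$ precisely for $i\le p/2$. Then
$$
\Phi_0=q\sum_{i\le p/2}x_i^2+\frac p2\sum_jy_j^2 .
$$
If $p\ge4$, this form takes the value $2q$ on one coroot of $\su(p)$ and vanishes on another, contrary to its invariance. So $p=2$ and $\fl=\mathfrak u(1,q)$. Now $C_0=\mathbb P_1$, and $N$ is a complex vector bundle of degree $\pm q$. By Corollary \ref{J}, $q$ is even.

\medskip\noindent
{\it The algebra $\so(2,2k)$, $k\ge3$.} Here $\bar\beta=\pm x_i$, so $x_i(\xi)=\pm s$ for all $i$. Thus $\xi$ is a multiple of a complex structure on $\R^{2,2k}$, and $\fl=\mathfrak u(1,k)$.

\medskip\noindent
{\it The algebra $\so^*(2k)$, $k\ge5$.} Here $\bar\beta=x_i+x_j$ with $i<j$. Only two values can occur, so all but one of the $x_i(\xi)$ are equal. The multiplicities are then $k-1$ and $\binom{k-1}2$. These are different, which is a contradiction.

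\medskip\noindent
{\it The algebra $\mathfrak e_{7(-25)}$.} This is excluded, because $n=27$ is odd.

\medskip\noindent
{\it The algebra $\mathfrak e_{6(-14)}$.} Here $\bar\beta=\frac12\sum_{i=1}^5\varepsilon_ix_i$, where $\varepsilon_i=\pm1$ and $\prod\varepsilon_i=1$. The ten products $\varepsilon_i\varepsilon_j$ are distinct non-trivial characters of this group of signs. Since $\bar\beta(\xi)^2$ is constant, it follows that $x_i(\xi)x_j(\xi)=0$ for $i\ne j$. So $\Delta_L$ is defined by fixing a single sign. It contains two roots which differ in the other four signs, and these roots are strongly orthogonal. Thus $L$ has the same real rank as $G$, namely two. This is again a contradiction.

\subsection{Case {\rm II}: there are two root lengths}

We show that this case does not occur.

\medskip\noindent
{\it The algebra $\so(2,2k+1)$, $k\ge1$.} Here the $\bar\beta$ are $0,\pm x_1,\dots,\pm x_k$. If $s\ne0$, then $l\le k<n/2$, contrary to Proposition \ref{Hermitian}. If $s=0$, then $\fl$ is the sum of $\so(2,2j+1)$ and a compact algebra, and the condition on the real rank forces $j=0$.

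In that case $\dim\fp_L=2$, and $\Ad(K)\fp_L$ is the set of tensors of rank at most one in $\fp=\R^2\otimes\R^{2k+1}$. This set contains $\fp_{H'}$ for $H'=SO(1,2k+1)$. Since $\dim\fp_{H'}=2k+1>2$, Theorem \ref{Kobayashi} gives a contradiction.

\medskip\noindent
{\it The algebra $\mathfrak{sp}(k,\R)$, $k\ge3$.} Here $\Delta=\{x_i+x_j:i\le j\}$ and $n=k(k+1)/2$. The group $W$ acts irreducibly on $\ft_0$, and no $\bar\beta$ is zero. So $\Phi_0$ is positive definite on $\ft_0$. Since $\xi\ne0$ lies in the kernel of $\Phi$, it is not in $\ft_0$. Thus $s\ne0$, and $l\ge k(k+1)/4$.

Write $\xi_i=x_i(\xi)$, and let $z<k$ be the number of indices with $\xi_i=0$. If $z\le1$, then
$$
l\le z+(k-z)^2/4<k(k+1)/4 .
$$
Hence $z\ge2$. For $\xi_j\ne0$, let $r_j$ be the number of indices $i$ with $\xi_i=-\xi_j$. Let $e_1,\dots,e_k$ be the basis dual to $x_1,\dots,x_k$. Counting roots, we obtain for $i\ne j$
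$$
\Phi(e_i-e_j)=\begin{cases}
2z+4&\text{if }\xi_i=\xi_j=0,\\
z+3+r_j&\text{if }\xi_i=0\ne\xi_j,\\
r_i+r_j-2&\text{if }\xi_i=-\xi_j\ne0 .
\end{cases}
$$
The vectors $e_i-e_j$ lie in $\ft_0$ and are conjugate under $W$, so all these values agree. The first two lines give $r_j=z+1$ whenever $\xi_j\ne0$. The third line therefore occurs, and its value is $2z$. This contradicts the first line.

\medskip\noindent
For Hermitian groups only the first two families of Theorem \ref{main} remain. Together with Theorem \ref{non-Hermitian}, this proves Theorem \ref{main}.

\medskip\noindent
Corollary \ref{space forms} follows. The first space in it is a flag domain of $SU(p,q)$, and it has compact quotients when $p=2$ and $q$ is even. The second is the base of an equivariant fibration with compact fibre whose total space is the flag domain $Sp(p,q)/(U(1)\times Sp(p-1,q))$, and this domain does not appear in Theorem \ref{main}.

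\end{document}
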